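\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Opt}{\operatorname{Opt}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\title{Metric Diameter of Polytopes is Strongly Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
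We prove the metric form of the polynomial Hirsch conjecture. In a $d$-dimensional polytope with $d+m$ facets, any two vertices are joined by a walk along edges whose length, in every norm, is $O(m^{3/2}\log m)$ times the diameter of the polytope in that norm. The cube gives a lower bound of $m$, and we show that no bound in terms of $d$ alone exists, even for $d=3$. As a consequence, the polynomial Hirsch conjecture holds for polytopes without superpolynomially short edges.

The proof carries the trapped variables of Natura's circuit diameter bound (2026) over to walks on the graph of the polytope. We bound the length of a walk and not its number of edges, so the polynomial Hirsch conjecture itself remains open.
\end{abstract}

\section{Introduction}

The simplex method solves a linear program by walking along the edges of its feasible region. How far such a walk has to go is one of the oldest questions in optimization.

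The usual measure is the number of edges, which leads to the \emph{combinatorial diameter}. For a $d$-dimensional polytope with $f$ facets, Hirsch proposed the bound $m\coloneqq f-d$. Santos~\cite{Santos} refuted it. The \emph{polynomial Hirsch conjecture} asks only for a bound polynomial in $f$, and is open. Kalai and Kleitman~\cite{KK} proved a quasi-polynomial bound, which Liu, Ge and Ye~\cite{LGY} recently refined to $m^{\frac12\log_2 m+O(1)}$.

One relaxation of the conjecture has now been resolved. In the \emph{circuit walks} of Borgwardt, Finhold and Hemmecke~\cite{BFH}, a step may follow any direction that could become an edge after translating the facets. Natura~\cite{Natura} showed that $O(m^2\log m)$ such steps always suffice. These walks may cross the interior of the polytope, however, so they give no information about its graph.

\subsection{Metric Diameter: A Relaxation That Keeps the Edges}

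We keep the walk on the graph and relax the way it is measured. An \emph{edge walk} is a sequence of vertices $x^{(0)},\dots,x^{(t)}$ in which consecutive vertices are adjacent. Its \emph{length} in a norm $\|\cdot\|$ is $\sum_i\|x^{(i+1)}-x^{(i)}\|$. For a polytope $P$, let $\diam(P)=\max_{x,y\in P}\|x-y\|$. The \emph{metric diameter} of $P$ in this norm is the least $\Lambda$ such that any two vertices are joined by an edge walk of length at most $\Lambda\cdot\diam(P)$.

\paragraph{The metric Hirsch problem.}
No edge is longer than $\diam(P)$, so the metric diameter is at most the combinatorial diameter. The polynomial Hirsch conjecture therefore requires a positive answer to the following question.
\begin{quote}
\emph{Is the metric diameter of every polytope, in every norm, bounded by a polynomial in the number of facets?}
\end{quote}
A negative answer would refute the conjecture by exhibiting a polytope in which every route between two vertices winds back and forth over a superpolynomial distance. We have not seen the question posed explicitly. The best general bounds known to us are the quasi-polynomial ones inherited from the combinatorial diameter.

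\subsection{Our Results: A Strongly Polynomial Bound on Length}

We answer the question affirmatively.

\begin{theorem}\label{thm:intro}
A $d$-dimensional polytope with $d+m$ facets, $m\ge2$, has metric diameter $O(m^{3/2}\log m)$ in every norm.
\end{theorem}

For each pair of vertices, a single walk works for all norms. The theorem follows from a scale-invariant statement that also covers unbounded polyhedra (Theorem~\ref{thm:main}).

The cube $[0,1]^m$ has metric diameter $m$ in the $\ell_\infty$-norm, so our bound is optimal up to a factor $O(\sqrt m\log m)$. One might hope that lengths are controlled by the dimension alone. They are not.

\begin{theorem}\label{thm:lower}
There are $3$-dimensional polytopes with arbitrarily large numbers $f$ of facets whose Euclidean metric diameter is $\Omega(f^{1/3})$.
\end{theorem}

\paragraph{Removing the dependence on the numbers.}
Our walk follows a parametric objective. Each doubling of the parameter costs a polynomial length, but the number of doublings depends on the numerical data. This alone gives a weakly polynomial bound. We use an extrapolation step, resembling Natura's, to show that all but $O(m\log m)$ doublings together contribute little.

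\paragraph{Length versus number of steps.}
The walk consists of at most $2m+2$ runs of the parametric simplex method~\cite{GS}, with objectives read off from the two endpoints. We prove no polynomial bound on its number of pivots. What follows is that only $O(m^{3/2}\log m/\delta)$ of its edges have length $\delta\cdot\diam(P)$ or more. Thus, in any counterexample to the polynomial Hirsch conjecture, the obstruction lies in edges that are superpolynomially short in every norm.

\subsection{Related Work on Edge Walks}

\paragraph{Polytopes with separated vertices.}
Kleinschmidt and Onn~\cite{KO} bounded the combinatorial diameter of lattice polytopes in $[0,k]^d$ by $dk$. Kitahara and Mizuno~\cite{KM} bounded the length of monotone simplex paths in terms of the ratio $\chi$ between the largest and smallest positive coordinate of any vertex in standard form. Our Corollary~\ref{cor:long} needs neither a lattice nor a lower bound on the slacks. It only needs long edges.

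\paragraph{Random parametric objectives.}
Brunsch and R\"oglin~\cite{BR} and Dadush and H\"ahnle~\cite{DH} randomized the objectives of the parametric simplex method to obtain diameter bounds in terms of the conditioning of the constraint matrix. We follow them in using such random objectives. Kelner and Spielman~\cite{KS} compared the perimeter of a two-dimensional shadow with its edge lengths after perturbing the right-hand side. Claim~\ref{claim:length} is in this tradition. It also resembles the analysis of the Steiner point by Bubeck et al.~\cite{BKLLS}, where movement is charged to the change in an averaged support function. For the number of edges, Black and Xue~\cite{BX} showed that every single parametric run between the extremes of a linear function can be exponentially long.

\paragraph{Circuit walks and interior point methods.}
Trapped variables were used by Dadush et al.~\cite{DKNV}. For circuit walks, the device that removes all numerical dependence is the elimination step of Natura~\cite{Natura}: extrapolate along a direction that hardly changes the trapped variables, then pull the result slightly toward a feasible point. Claim~\ref{claim:extrapolate} resembles this step. To find the direction we use thresholds that are, up to normalization, the singular values of the lifting operator of Allamigeon et al.~\cite{ADLNV}. Dadush, Kober and Koh~\cite{DKK} applied those to circuit walks. Both papers also contain amortized counts related to Claim~\ref{claim:critical}.

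\paragraph{Comparison of bounds.}
In the table, $n$ is the number of variables in standard form.
\begin{center}
\begin{tabular}{lllcc}
\toprule
\textbf{Reference}&\textbf{Walk}&\textbf{Measure}&\textbf{Bound}&\textbf{Numerical parameter}\\
\midrule
Kleinschmidt--Onn~\cite{KO}&edges&steps&$dk$&lattice box size $k$\\
Kitahara--Mizuno~\cite{KM}&edges&steps&$O(nm\chi\log(m\chi))$&$\chi$\\
Liu--Ge--Ye~\cite{LGY}&edges&steps, length&$m^{\frac12\log_2m+O(1)}$&none\\
Natura~\cite{Natura}&circuits&steps&$O(m^2\log m)$&none\\
\textbf{This paper}&edges&length&$O(m^{3/2}\log m)$&none\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation and recalls two standard facts. Section~\ref{sec:bound} proves the upper bound and its consequences, and ends with the proof of Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

We work with polyhedra in standard form,
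\begin{equation}\label{sys:P}\tag{P}
P=\{x\in\R^n:\mA x=b,\ x\ge\0\},\qquad \mA\in\R^{m\times n},\quad m\ge2.
\end{equation}
A $d$-dimensional polytope with $d+m$ facets is affinely isomorphic to such a polyhedron, through its slack variables. The columns of $\mA$ in the support of a vertex are linearly independent. Products $x\circ y$, quotients $x/y$ and minima of vectors are taken coordinatewise. We set $0/0=0$ and $1/0=\infty$.

For $w\in\R^n_{>0}$, the minimizers of $\pr wx$ over $P$ form a bounded face $\Opt(w)$. For a bounded edge $e$, let $h_e$ be the difference of its endpoints, in either order, and let
\[
N_e=\{w\in\R^n_{>0}:\Opt(w)=e\}.
\]
This is a relatively open subset of the hyperplane $h_e^\perp$. Let $\sigma_e$ be Lebesgue measure on $h_e^\perp$ divided by $\|h_e\|_2$. If $h_{e,j}\neq0$, then the coordinates $w_{-j}=(w_i)_{i\neq j}$ parametrize $h_e^\perp$, and
\begin{equation}\label{eq:sigma}
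d\sigma_e=dw_{-j}/|h_{e,j}|.
\end{equation}

\begin{lemma}[Area formula, {\cite[Section 3.3]{EG}}]\label{lem:area}
Let $U\subseteq\R^n$ be open, let $\Psi:U\to\R^n$ be continuously differentiable, and let $\varphi:U\to\R_{\ge0}$ be measurable. Then
$\int_{\R^n}\sum_{p\in\Psi^{-1}(\xi)}\varphi(p)\,d\xi=\int_U\varphi\,|\det D\Psi|$.
\end{lemma}

The \emph{positive index} of a quadratic form is the largest dimension of a subspace on which it is positive definite.

\begin{lemma}\label{lem:forms}
Two positive semidefinite quadratic forms with positive definite sum are diagonal in a common basis. Subtracting $r$ squares of linear functions from a quadratic form lowers its positive index by at most $r$.
\end{lemma}
\begin{proof}
For the first statement, apply the spectral theorem to one form, using the sum as the inner product. For the second, restrict to the common kernel of the $r$ functions.
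\end{proof}

\section{A strongly polynomial bound}\label{sec:bound}

Our main theorem measures each coordinate relative to its size at the two endpoints.

\begin{theorem}\label{thm:main}
Let $u,v$ be vertices of a polyhedron of the form \eqref{sys:P}. There is an edge walk $u=x^{(0)},\dots,x^{(t)}=v$, all of whose vertices are supported in $\supp(u+v)$, such that
\[
\sum_{i=0}^{t-1}\left\|\frac{x^{(i+1)}-x^{(i)}}{u+v}\right\|_2=O(m^{3/2}\log m).
\]
\end{theorem}

We first derive Theorem~\ref{thm:intro} and a bound on the combinatorial diameter.

\begin{corollary}\label{cor:norm}
If $P$ is bounded, the walk of Theorem~\ref{thm:main} has length $O(m^{3/2}\log m)\cdot\diam(P)$ in every norm.
\end{corollary}
\begin{proof}
Let $h$ be a step of the walk and let $\delta=\|h/(u+v)\|_2$. Then $|h_j|\le\delta(u_j+v_j)$ for all $j$, so both points $\frac12(u+v\pm h/\delta)$ lie in $P$. Their difference is $h/\delta$. Hence $\|h\|\le\delta\cdot\diam(P)$, and we sum over the steps.
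\end{proof}

\begin{corollary}\label{cor:long}
Suppose that $P$ is bounded and that every edge is at least $\ell$ times as long as the longest chord of $P$ parallel to it. Then the combinatorial diameter of $P$ is $O(m^{3/2}\log m/\ell)$. The hypothesis holds in particular if, in some norm, every edge has length at least $\ell\cdot\diam(P)$.
\end{corollary}
\begin{proof}
In the previous proof, $h/\delta$ is a chord parallel to $h$. So $\delta\ge\ell$ for every step.
\end{proof}

\subsection{Algorithmic Overview}

We discard the variables outside $\supp(u+v)$ and rescale so that $u+v=\1$. We draw a random objective $\xi\in[1,2]^n$ and connect its optimal vertex to each of $u$ and $v$. Consider the half that ends at $v$.

\paragraph{Trapped variables.}
We raise a parameter $\lambda$ from $1$ to $\infty$ and follow the optimum for the costs $\xi_j\min\{\lambda,1/v_j\}$. Variable $j$ becomes \emph{trapped} when $\lambda$ reaches $1/v_j$, and its cost then stops growing. The optimal value $F(\lambda)$ never exceeds the cost of $v$, which is at most $2n$. So a trapped variable satisfies $x_j\le2nv_j$ for the rest of the walk.

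\paragraph{The cost of one doubling.}
While $\lambda$ doubles, the expected distance travelled is $O(\sqrt{n\Delta\log n})$, where $\Delta$ is the expected increase of $F$ during the previous doubling. These increases sum to at most $2n$. Their square roots, however, could have an arbitrarily large sum if the increase were spread thinly over many doublings.

\paragraph{Extrapolation.}
We rule this out. There are $O(n)$ \emph{critical} values of $\lambda$. Far from them, we can halve the untrapped coordinates of the current optimum while barely moving the trapped ones. The resulting point may be slightly infeasible, so we pull it toward a point of the segment $[u,v]$. This produces a solution for $2\lambda$ of almost the same cost. Hence the increments of $F$ decay geometrically away from the critical values. Unlike in~\cite{Natura}, the walk never moves toward the extrapolated point. That point only certifies that the walk cannot move much.

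\subsection{Formal Algorithm and Proof of Theorem~\ref{thm:main}}

\begin{algorithm}[H]
\caption{An edge walk of strongly polynomial expected length}\label{alg}
\KwIn{Distinct vertices $u,v$ of a polyhedron \eqref{sys:P}}
\KwOut{An edge walk from $u$ to $v$}
Delete the variables outside $\supp(u+v)$, and let $n$ be the number that remain\;
Rescale the variables so that $u+v=\1$\;
$k\gets\lceil\log_2(2n)\rceil$\;
Draw $\xi_1,\dots,\xi_n$ independently with density $p(s)=k(s-1)^{k-1}$ on $[1,2]$\;
\For{$x^*\in\{u,v\}$}{
Record the vertices visited by $\Opt(\xi\circ\min\{\lambda\1,\,\1/x^*\})$ as $\lambda$ grows from $1$ to $\infty$\;
}
\Return{the walk for $u$ in reverse, followed by the walk for $v$}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $u\ne v$, and we analyze Algorithm~\ref{alg}. Deleting variables restricts $P$ to a face, whose edges are edges of $P$. From now on, $P$, $\mA$ and $n$ refer to the restricted and rescaled system. Then $2\le n\le2m$, $k\ge2$ and $\0\le v\le\1$, and the quantity to be bounded is the Euclidean length.

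Both recorded walks start at $\Opt(\xi)$. By symmetry, it suffices to show that the walk for $v$ has expected length $O(n^{3/2}\log n)$.

For $\lambda>0$, put
\[
a(\lambda)=\min\{\lambda\1,\1/v\},\qquad w(\lambda)=\xi\circ a(\lambda),\qquad F(\lambda)=\min_{x\in P}\pr{w(\lambda)}x.
\]
The function $F$ is concave and nondecreasing, being a minimum of such functions. Comparing with $v$ shows that every $x\in\Opt(w(\lambda))$ satisfies
\begin{equation}\label{eq:budget}
\|a(\lambda)\circ x\|_1\le F(\lambda)\le\pr{w(\lambda)}v\le2n.
\end{equation}

The \emph{breakpoints} are $1$ and the numbers $1/v_j$ with $v_j>0$. They cut $(1,\infty)$ into open intervals, called \emph{phases}. During a phase, the trapped set $T=\{j:\lambda v_j>1\}$ and its complement $S$ are constant. We have $a_j(\lambda)=1/v_j$ on $T$ and $a_j(\lambda)=\lambda$ on $S$. The derivative $\dot w$ of $w(\lambda)$ therefore equals $w_j/\lambda$ on $S$ and $0$ on $T$.

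\begin{claim}\label{claim:generic}
Almost surely, $\Opt(w(\lambda))$ is a single vertex $x(\lambda)$ for all but finitely many $\lambda\ge1$. No exceptional value is a breakpoint or a power of two. At each exceptional value, $\Opt(w(\lambda))$ is an edge, and $x(\lambda)$ passes from one end of it to the other. Moreover, $x(\lambda)=v$ for all large $\lambda$.
\end{claim}
\begin{claimproof}
Almost surely, $\pr{w(\lambda)}{h_e}\ne0$ for every bounded edge $e$ whenever $\lambda$ is a breakpoint or a power of two. On a phase, $\pr{w(\lambda)}{h_e}$ is affine in $\lambda$ and not identically zero. So it has at most one zero there, and it changes sign at that zero. Away from these finitely many zeros, the optimum is a single vertex and is locally constant.

A given face of dimension at least two is optimal only if $w(\lambda)$ lies in a fixed subspace $L$ of dimension at most $n-2$. For a phase $J$, the vectors $\xi$ for which this happens lie in the image of $J\times L$ under the smooth map $(\lambda,w)\mapsto w/a(\lambda)$. That image is a null set. So at an exceptional value the optimal face is an edge $e$, and the sign change of $\pr{w(\lambda)}{h_e}$ moves the optimum across $e$.

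Finally, every vertex other than $v$ has a positive coordinate outside $\supp(v)$. Its cost therefore tends to infinity, and by \eqref{eq:budget} it is not optimal for large $\lambda$.
\end{claimproof}

We call the exceptional values \emph{pivots}.

\paragraph{The cost of one doubling.}
For $i\ge0$, let $\Delta_i=\E[F(2^i)-F(2^{i-1})]$. By \eqref{eq:budget},
\begin{equation}\label{eq:total}
\Delta_i\ge0\qquad\text{and}\qquad\sum_{i\ge0}\Delta_i\le2n.
\end{equation}

\begin{claim}\label{claim:length}
The expected length travelled while $\lambda$ ranges over $I=[2^i,2^{i+1}]$ is at most $4\sqrt{nk\Delta_i}$.
\end{claim}
\begin{claimproof}
Let $\rho_\lambda$ be the density of $w(\lambda)$. On the set of triples $(e,\lambda,w)$, with $e$ a bounded edge, $\lambda\in I$ and $w\in N_e$, define the measure
\[
d\mu=\rho_\lambda(w)\,d\sigma_e(w)\,d\lambda.
\]
Fix an edge $e$ and a phase $J$. Consider $\Psi(\lambda,w)=w/a(\lambda)$ on $J\times N_e$. The preimages of $\xi$ correspond to the pivots along $e$ in this phase. With $D=\operatorname{diag}(a(\lambda))$, the derivative of $\Psi$ is $-D^{-1}\dot w$ in the $\lambda$-direction and $D^{-1}$ along $h_e^\perp$. Hence
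\[
|\det D\Psi|=\frac{|\pr{\dot w}{h_e}|}{\|h_e\|_2\det D}.
\]
The density of $\xi$ at $\Psi(\lambda,w)$ equals $\rho_\lambda(w)\det D$. So Lemma~\ref{lem:area} gives, for every measurable $\varphi\ge0$,
\begin{equation}\label{eq:rice}
\E\sum_{\text{pivots in }I}\varphi(e,\lambda,w(\lambda))=\int\varphi\,|\pr{\dot w}{h_e}|\,d\mu.
\end{equation}
Take $\varphi=\|h_e\|_2$. By Cauchy--Schwarz, the expected length is at most
\begin{equation}\label{eq:cs}
\left(\int\pr{\dot w}{h_e}^2\,d\mu\right)^{1/2}\left(\int\|h_e\|_2^2\,d\mu\right)^{1/2}.
\end{equation}

\emph{The first integral.} At a pivot along $e$, the slope $F'(\lambda)=\pr{\dot w}{x(\lambda)}$ drops by exactly $|\pr{\dot w}{h_e}|$. Since $F$ is concave and nondecreasing, the drops in $I$ sum to at most the right derivative of $F$ at $2^i$. This derivative is at most $(F(2^i)-F(2^{i-1}))/2^{i-1}$. Applying \eqref{eq:rice} with $\varphi=|\pr{\dot w}{h_e}|$, we get
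\begin{equation}\label{eq:first}
\int\pr{\dot w}{h_e}^2\,d\mu\le\Delta_i/2^{i-1}.
\end{equation}

\emph{The second integral.} Fix $\lambda\in I$ and a coordinate $j$, and write $a=a(\lambda)$. The density of $w_j$ is $\pi(s)=p(s/a_j)/a_j$ on $[a_j,2a_j]$. It satisfies $\pi(a_j)=0$ and $\pi'\ge0$.

For almost every $w_{-j}$, the $j$-th coordinate of the optimal vertex is a nonnegative, nonincreasing step function $x_j(s)$ of the cost $s=w_j$. It drops by $|h_{e,j}|$ wherever $w$ crosses $N_e$. Writing $\pi(s)$ as an integral of $\pi'$ gives
\[
\sum_{s\in[a_j,2a_j]}(\text{drop at }s)\,\pi(s)\le\int_{a_j}^{2a_j}\pi'(s)\,x_j(s)\,ds.
\]
Now average over $w_{-j}$. Use \eqref{eq:sigma} on the left, and $\pi'(w_j)/\pi(w_j)=(k-1)/(a_j(\xi_j-1))$ on the right. This yields
\[
\sum_eh_{e,j}^2\int_{N_e}\rho_\lambda\,d\sigma_e\le\E\left[\frac{(k-1)\,x_j(\lambda)}{a_j(\xi_j-1)}\right].
\]
Since $a\ge\1$, inequality \eqref{eq:budget} gives $\sum_jx_j(\lambda)/a_j\le2n$. The variables $U_j=(\xi_j-1)^k$ are uniform on $[0,1]$, so $\E\,U_j^{-1/2}=2$. By Jensen's inequality,
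\[
\E\max_j\frac1{\xi_j-1}\le\E\Big(\sum_jU_j^{-1/2}\Big)^{2/k}\le(2n)^{2/k}\le4.
\]
Summing over $j$ and integrating over $\lambda\in I$, we obtain $\int\|h_e\|_2^2\,d\mu\le8nk\cdot2^i$. Substituting this and \eqref{eq:first} into \eqref{eq:cs} proves the claim.
\end{claimproof}

\paragraph{Critical values.}
Let $W=\ker(\mA)$ and $d=\dim W$. For a phase $J$ with sets $T$ and $S$, define two quadratic forms on $W$:
\[
\alpha(h)=\sum_{j\in T}h_j^2/v_j^2,\qquad\beta(h)=\sum_{j\in S}h_j^2.
\]
Then $\|a(\lambda)\circ h\|_2^2=\alpha(h)+\lambda^2\beta(h)$ for $\lambda\in J$. By Lemma~\ref{lem:forms}, both forms are diagonal in some basis $g^{(1)},\dots,g^{(d)}$ of $W$. The \emph{thresholds} of $J$ are
\[
\theta_l=\sqrt{\alpha(g^{(l)})/\beta(g^{(l)})}\in[0,\infty],\qquad l=1,\dots,d.
\]
Let $K$ be the set of \emph{critical values}: all breakpoints, together with those thresholds of each phase that lie in that phase. The set $K$ does not depend on $\xi$.

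\begin{claim}\label{claim:critical}
$|K|\le2n+1$.
\end{claim}
\begin{claimproof}
There are at most $n+1$ breakpoints. For a phase $J$, let $r_J(\lambda)$ be the number of its thresholds smaller than $\lambda$. For finite $\lambda$, this is the positive index of $\lambda^2\beta-\alpha$. A phase $J=(\kappa,\kappa')$ contains at most $r_J(\kappa')-r_J(\kappa)$ of its thresholds.

Suppose that $J'$ is the phase after $J$. At $\lambda=\kappa'$, the form $\lambda^2\beta-\alpha$ of $J'$ is obtained from that of $J$ by subtracting $2h_j^2/v_j^2$ for each $j$ with $1/v_j=\kappa'$. By Lemma~\ref{lem:forms}, $r_J(\kappa')-r_{J'}(\kappa')$ is at most the number of such $j$. All values of $r_J$ lie in $[0,d]$. Telescoping over the phases therefore bounds the number of critical thresholds by $d+|\supp(v)|$. This is at most $n$, because the columns in $\supp(v)$ are independent.
\end{claimproof}

\paragraph{Extrapolation step analysis.}
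For $\lambda\ge1$, measure the closeness of $\lambda$ to a critical value by
\[
\eps(\lambda)=\max_{\kappa\in K}\min\{\lambda/\kappa,\kappa/\lambda\}.
\]

\begin{claim}\label{claim:extrapolate}
For every $\xi\in[1,2]^n$ and every $\lambda\ge1$, we have $F(2\lambda)-F(\lambda)\le40n^2\eps(\lambda)$.
\end{claim}
\begin{claimproof}
Write $\eps=\eps(\lambda)$. If $\eps>1/2$, the claim follows from \eqref{eq:budget}. So assume $\eps\le1/2$. Then $\lambda$ lies in a phase $J$. Since the breakpoints are critical,
\begin{equation}\label{eq:far}
1/\lambda\le\eps,\qquad\lambda v_j\le\eps\quad(j\in S),\qquad1/(\lambda v_j)\le\eps\quad(j\in T).
\end{equation}
Put $a=a(\lambda)$ and $a'=a(2\lambda)$. By \eqref{eq:far}, $a'_j=2a_j=2\lambda$ on $S$ and $a'_j=a_j$ on $T$.

Each threshold of $J$ is either critical or separated from $\lambda$ by an endpoint of $J$, possibly coinciding with that endpoint. Hence every $l$ satisfies $\theta_l\le\eps\lambda$ or $\theta_l\ge\lambda/\eps$.

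Let $x\in\Opt(w(\lambda))$ and $h=x-v\in W$. By \eqref{eq:budget} and $a\circ v\le\1$, we have $\|a\circ h\|_2\le3n$. Expand $h$ in the basis $g^{(l)}$ and write $h=s+r$, where $s$ collects the terms with $\theta_l\le\eps\lambda$. As both forms are diagonal,
\[
\alpha(s)\le\eps^2\lambda^2\beta(h)\le(3n\eps)^2,\qquad\lambda^2\beta(r)\le\eps^2\alpha(h)\le(3n\eps)^2.
\]
Thus $|a_js_j|\le3n\eps$ for $j\in T$, and $|a_jr_j|\le3n\eps$ for $j\in S$.

We extrapolate to the point $y=x-s/2$, which satisfies $\mA y=b$. For $j\in T$, we have $a'_jy_j-a_jx_j=-a_js_j/2$. For $j\in S$, substituting $s_j=x_j-v_j-r_j$ gives $a'_jy_j-a_jx_j=a_j(v_j+r_j)$. Together with \eqref{eq:far}, this shows that
\begin{equation}\label{eq:y}
|a'_jy_j-a_jx_j|\le4n\eps\qquad\text{for all }j.
\end{equation}

To restore nonnegativity, we pull $y$ toward
\[
q=\Big(1-\frac1{2\lambda}\Big)v+\frac1{2\lambda}u=\Big(1-\frac1\lambda\Big)v+\frac1{2\lambda}\1\in P.
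\]
By \e qref{eq:far}, $a'_jq_j=1+2\lambda v_j(1-1/\lambda)\in[1,2]$ for $j\in S$. Likewise, $a'_jq_j=1-1/\lambda+1/(2\lambda v_j)\in[\frac12,2]$ for $j\in T$. Set $\eta=8n\eps$. Then \eqref{eq:y} gives
\[
0\le a_jx_j\le a'_j(y_j+\eta q_j)\le a_jx_j+20n\eps\qquad\text{for all }j.
\]
So $z=(y+\eta q)/(1+\eta)$ lies in $P$, and
\[
F(2\lambda)\le\pr{w(2\lambda)}z\le\sum_j\xi_j(a_jx_j+20n\eps)\le F(\lambda)+40n^2\eps.\qedhere
\]
\end{claimproof}

It remains to sum over the doublings. Call an index $i$ \emph{near} if $i=0$ or $\eps(2^{i-1})>n^{-2}$, and \emph{far} otherwise.

Each critical value makes at most $4\log_2n+1$ indices near. By Claim~\ref{claim:critical}, there are $O(n\log n)$ near indices. So Cauchy--Schwarz and \eqref{eq:total} give
\[
\sum_{i\text{ near}}\sqrt{\Delta_i}=O(n\sqrt{\log n}).
\]
For a fixed $\kappa\in K$, consider the numbers $\min\{2^{i-1}/\kappa,\kappa/2^{i-1}\}$ that are at most $n^{-2}$. They lie in two geometric sequences of ratio $1/2$, so their square roots sum to at most $7/n$. By Claim~\ref{claim:extrapolate},
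\[
\sum_{i\text{ far}}\sqrt{\Delta_i}\le\sqrt{40}\,n\sum_{i\text{ far}}\sqrt{\eps(2^{i-1})}\le\sqrt{40}\,n\cdot\frac{7|K|}n=O(n).
\]
By Claim~\ref{claim:length}, the expected length of the walk for $v$ is at most
\[
4\sqrt{nk}\sum_{i\ge0}\sqrt{\Delta_i}=O(n^{3/2}\log n).
\]
The same bound holds for $u$. Since $n\le2m$, some choice of $\xi$ gives the required walk.
\end{proof}

\subsection{Approximate Monotonicity}

The circuit walks of~\cite{Natura} are monotone for all objectives minimized at the target. Our edge walks need not be monotone. They do have bounded total variation, again for all such objectives at once.

\begin{corollary}\label{cor:variation}
For every affine function $\varphi$ that is nonnegative on $P$, the walk of Theorem~\ref{thm:main} satisfies
\[
\sum_i|\varphi(x^{(i+1)})-\varphi(x^{(i)})|\le O(m^{3/2}\log m)\cdot(\varphi(u)+\varphi(v)).
\]
In particular, if $v$ minimizes $\pr cx$ over $P$, then the total variation of the objective along the walk is $O(m^{3/2}\log m)$ times the initial gap $\pr c{u-v}$.
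\end{corollary}
\begin{proof}
By linear programming duality, $\varphi(x)=\pr sx+\gamma$ on $P$ for some $s\ge\0$ and $\gamma\ge0$. Consider a step $h$ with $\|h/(u+v)\|_2=\delta$. It changes $\varphi$ by at most $\sum_js_j|h_j|\le\delta\pr s{u+v}\le\delta(\varphi(u)+\varphi(v))$. Now sum over the steps. For the last statement, take $\varphi(x)=\pr c{x-v}$.
\end{proof}

Exact monotonicity can behave very differently. Black~\cite{Black} shows that the monotone diameter of lattice polytopes in $[0,3]^d$ is not polynomial in $d$. We leave open whether Theorem~\ref{thm:intro} holds for monotone walks.

\subsection{A Lower Bound in Dimension Three}

The construction spreads a small amount of forced movement over many scales. This is the behavior that Claim~\ref{claim:extrapolate} limits in terms of the number of facets.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix an integer $q\ge3$, and put $L=q^2$ and $c=\cos(\pi/q)$. For $l\in\{1,\dots,L\}$, let $r_l=c^{-2(l-1)}$. Let $\nu_{l,1},\dots,\nu_{l,q}\in\R^2$ be the unit vectors at angles $(2j+l)\pi/q$, and define
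\[
G_l(y)=\max_j\pr{\nu_{l,j}}y-r_l.
\]
Then $c\|y\|_2-r_l\le G_l(y)\le\|y\|_2-r_l$. Set $R=(r_L+1)/c$, which is bounded independently of $q$. Set $\gamma=1/c-1\in(0,1]$ and choose $M>R/\gamma$. Consider
\[
P=\{(y,z)\in\R^2\times\R:\ 0\le z\le1,\ \ z\ge M^{l-L}G_l(y)\text{ for }l=1,\dots,L\}.
\]
It has $f\le q^3+2$ facets. On $P$ we have $G_L(y)\le1$, so $\|y\|_2\le R$ and $\diam(P)=O(1)$.

The $q$ linear inequalities that make up the $l$-th condition form \emph{group} $l$. The inequality $z\ge0$ is group $0$, and $z\le1$ is group $L+1$. We claim that inequalities from groups $l$ and $l'\ge l+2$ are never tight at the same point of $P$. There are two cases.
\begin{itemize}
\item Suppose $l'\le L$. Tightness in group $l'$ gives $G_{l'}(y)\ge0$. So $\|y\|_2\ge r_{l+2}$, and therefore $G_{l+1}(y)\ge\gamma$. Then $z\ge M^{l+1-L}\gamma>M^{l-L}R$, so no inequality of group $l$ is tight.
\item Suppose $l'=L+1$. Then $z=1$. Tightness in group $l\le L-1$ would give $z\le R/M<1$.
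\end{itemize}

Take any edge walk from a vertex with $z=0$ to a vertex with $z=1$. For $l\in\{1,\dots,L\}$, let $(y_l,z_l)$ be the last vertex of the walk at which an inequality from a group smaller than $l$ is tight. These vertices occur in order of $l$, and none is the final vertex.

At $(y_l,z_l)$, all tight groups are at most $l$. At the next vertex, all tight groups are at least $l$. So the edge between them is defined by at least two inequalities of group $l$. It follows that $\|y_l\|_2\ge r_l\ge1$ and that $y_l$ bisects two neighboring vectors $\nu_{l,j}$. The angle of $y_l$ is thus $(l+1)\pi/q$ modulo $2\pi/q$.

Consequently, $y_l$ and $y_{l+1}$ make an angle of at least $\pi/q$, and $\|y_{l+1}-y_l\|_2\ge2\sin(\pi/(2q))\ge2/q$. The walk has length at least $2(L-1)/q=\Omega(q)=\Omega(f^{1/3})$. Finally, $f$ tends to infinity with $q$, since each group $l\in\{1,\dots,L\}$ contributes a facet.
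\end{proof}

\end{document}
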